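# The final state of spherically symmetric Einstein–Yang–Mills spacetimes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every future-complete, spherically symmetric, purely magnetic solution of the SU(2) Einstein–Yang–Mills equations converges to a single static solution whose mass is the final Bondi mass. No smallness is assumed. For a class of large-amplitude data outside a large black hole we also prove completeness. In that class the basins of the two Schwarzschild vacua are open and are separated by a threshold set, which contains data converging to coloured black holes.

## 1. Introduction

### The equations

In Bondi coordinates, the metric and the purely magnetic connection are

$$g=-AS\,du^2-2S\,du\,dr+r^2d\Omega^2,\qquad w\tau_1\,d\vartheta+(w\sin\vartheta\,\tau_2+\cos\vartheta\,\tau_3)\,d\varphi .$$

Write $A=SN$ and $N=1-2m/r$, and put

$$\theta=w_r,\quad f=w(1-w^2),\quad W=\tfrac14(1-w^2)^2,\quad V=\frac{2W}{r^2},\quad D=\partial_u-\frac A2\partial_r,\quad P=Dw .$$

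The Einstein–Yang–Mills (EYM) equations are

$$S_r=2S\theta^2/r,\qquad (rA)_r=S(1-2V),\tag{1.1}$$

$$2\theta_u=(A\theta)_r+Sf/r^2,\tag{1.2}$$

$$Sm_u=\tfrac12A^2\theta^2-2P^2 .\tag{1.3}$$

Equations (1.1) and (1.2) give

$$m_r=N\theta^2+V,\quad A_r=\frac{2S(m-rV)}{r^2},\quad 2P_r=\frac{Sf}{r^2},\quad 2D\theta=G:=A_r\theta+\frac{Sf}{r^2}.\tag{1.4}$$

An *ingoing ray* is an integral curve $r=\rho(u)$ of $D$, so $\rho'=-A/2$.

**Definition.** A *future-complete solution* is a smooth solution on $[0,\infty)\times(r_-,\infty)$, for some $r_-\ge0$, such that:

* (a) $S>0$ and $0<N\le1$; also $S\to1$ as $r\to\infty$, and $rA\to0$ as $r\downarrow r_-$;
* (b) for all $U,k\geq0$, $|\partial_r^k\theta|\le C_{U,k}r^{-2-k}$ when $u\le U$ and $r\ge r_-+1$.

Thus $u$ is Bondi time, and null infinity is future complete. The constants in (b) may grow arbitrarily with $U$. The case $r_-=0$ covers collapse from a regular centre, whether or not a black hole forms.

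The Bondi mass $M(u)=m(u,\infty)$ is nonincreasing. We denote its limit by $M_\infty$.

Consider a static solution with finite mass and $S(\infty)=1$, on the maximal interval $(r_h,\infty)\subset(0,\infty)$ where it is smooth and $N>0$. Call it *admissible* if $N\le1$ there. We use the following classification.

**Theorem** (Smoller–Wasserman [SW1]; see [SW2, Theorems 2.2 and 2.6]). *An admissible static solution is one of the following.*

1. *Minkowski space or a Bartnik–McKinnon soliton. Here $r_h=0$ and the centre is regular.*
2. *A black hole, analytic at $r_h>0$, with $N(r_h)=0<N'(r_h)$. It is Schwarzschild ($w\equiv\pm1$), Reissner–Nordström ($w\equiv0$), or coloured ($w$ nonconstant).*
3. *Extreme Reissner–Nordström ($w\equiv0$).*

*Unless $w\equiv0$, one has $(w^2,rw')\to(1,0)$ as $r\to\infty$.*

### Results

**Theorem 1.** *For every future-complete solution there is an admissible static solution $(w_*,S_*,A_*)$, with mass $M_\infty$ and $r_h\ge r_-$, such that*

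$$(w,w_r,S,A)(u,\cdot)\to(w_*,w_*',S_*,A_*)\qquad(u\to\infty)$$

*locally uniformly on $(r_h,\infty)$.*

In particular, if $\sup 2m/r<1$, the limit is Minkowski space when $M_\infty=0$ and a Bartnik–McKinnon soliton otherwise. Also, a future-complete solution that is periodic in $u$ is static.

For the second result, fix $\mu>0$. Let $X$ be the set of smooth functions $w$ on $[2\mu,\infty)$ that equal $1$ near $2\mu$ and satisfy

$$\|\theta\|_k:=\sum_{j\le k}\sup r^{2+j}|\partial_r^j\theta|<\infty\quad\text{for all }k .$$

Give $X$ the metric $\|\theta-\tilde\theta\|_0$. Each $w\in X$ determines

$$S=\exp\Big(-\int_r^\infty\frac{2\theta^2}{s}ds\Big),\qquad rA=\int_{2\mu}^rS(1-2V)\,ds .\tag{1.5}$$

These data describe a Yang–Mills field outside a Schwarzschild black hole of mass $\mu$.

**Theorem 2.** *Let $B\ge2$, let $\mu\ge\mu_0(B)$ be large, and set*

$$\mathcal D=\{w_0\in X:\ \sup|w_0|<B,\ M(0)<\mu+B/\mu\}.$$

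1. *Every $w_0\in\mathcal D$ generates a future-complete solution with $r_-=2\mu$. It converges to a static black hole.*
2. *The sets $\mathcal D_\pm\subset\mathcal D$ of data converging to Schwarzschild with $w_*\equiv\pm1$ are open. Hence every continuous path in $\mathcal D$ from $\mathcal D_-$ to $\mathcal D_+$ meets $\mathcal T=\mathcal D\setminus(\mathcal D_+\cup\mathcal D_-)$.*
3. *Such paths exist within the open set $\{M(0)<\mu+1/(4\mu)\}$. In this set, every element of $\mathcal T$ converges to a coloured black hole.*

Theorem 1 assumes completeness, so it does not prove weak cosmic censorship, and it gives no rate. I do not claim that $\mathcal T$ is a manifold, or determine the number of zeros of $w_*$.

### Previous results

For a self-gravitating massless scalar field, Christodoulou [Ch] proved that positive final Bondi mass leads to a Schwarzschild exterior. Dafermos and Rodnianski [DR1] obtained rates and allowed a Maxwell field. Those models have neither solitons nor hair. The EYM system has infinitely many solitons and coloured black holes [BK, Bi, SWYM, BFM].

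To my knowledge, the large-data final state for EYM was known only numerically. Choptuik, Chmaj and Bizoń [CCB] observed a soliton at the threshold of collapse. Choptuik, Hirschmann and Marsa [CHM] observed coloured black holes between the two Schwarzschild basins; see also [R].

The rigorous dynamical results include small-data stability [F], extension principles (Li–Wang [LW]) and trapped surface formation (Athanasiou–Mondal–Yau [AMY]). On a *fixed* Schwarzschild background, Ghanem and Häfner [GH] proved decay for small energy, and Häfner and Huneau [HH] proved instability of nontrivial static fields. The large-data threshold on that background was studied numerically in [BRZ].

### Method

Our argument has parallels with the catenoid paper of Donninger, Krieger, Szeftel and Wong [DKSW]. After reduction to a $1+1$ quasilinear equation, each of their dangerous terms either has a decaying weight or belongs to an exact divergence. They estimate top derivatives along the true characteristics, and reach the unstable static solution by shooting between two disjoint open sets. A divergence identity and characteristics also appear in §2 and §4, and we use the shooting in §6.

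Their linear dispersive theory is unavailable for large data. We replace it by proving that non-radiating solutions are static, a strategy due to Duyckaerts, Kenig and Merle [DKM] and recently used for the Skyrme model by Jeong [J]. In those works the equation is perturbative at large radius. Here it is not, because an order-one change of $w$ at scale $r$ costs energy only $1/r$. Sections 3 and 4 overcome this.

## 2. A divergence identity and uniform bounds

Fix a future-complete solution. Then $0<A\le S\le1$. By (b) and (1.4), $P$ has a limit $\nu(u)$ as $r\to\infty$, and

$$2w_u=A\theta+2\nu(u)-\int_r^\infty\frac{Sf}{s^2}ds .\tag{2.1}$$

Letting $r\to\infty$ in (1.3) gives $M'=-2\nu^2$, so $\nu\in L^2(0,\infty)$. Since $r-rA\to2M(u)$, (1.1) gives

$$rA=r-2M(u)+\int_r^\infty(1-S+2SV)\,ds\ \ge\ r-2M(0).\tag{2.2}$$

Put $R=8M(0)+r_-+3$. On $r\ge R$ we have $N,S\ge A\ge3/4$. By (1.4), $\int_R^\infty(\theta^2+V)\,dr\le C$, and hence $|w(u,R)|\le C$. From now on, constants are independent of $u$.

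Multiply (1.2) by $r^2\theta$ and use $f\theta=-\partial_rW$. With

$$H=\tfrac12r^2A\theta^2-SW,$$

we get $\partial_u(r^2\theta^2)=H_r+(\tfrac12r^2A_r-rA)\theta^2+S_rW$. The two terms containing $W\theta^2$ cancel, by (1.1) and (1.4). This leaves

$$\boxed{\ \partial_u(r^2\theta^2)=\partial_rH-S(r-3m)\theta^2\ }\tag{2.3}$$

**Proposition 3.** *On $[0,\infty)\times[R,\infty)$,*

$$|\theta|\le C/r,\qquad |w|\le C\log r,\qquad|\partial_r^k\theta|\le C_kr^{-1-k}(\log r)^{c_k}.$$

*Along the ingoing ray through $(u_1,r_1)$, with $r_1\ge R$,*

$$\int_0^{u_1}W\rho^{-2}\,du\le C/r_1 .\tag{2.4}$$

*Proof.* For $u\le u_1$ we have $\rho\ge r_1$ and $3/8\le-\rho'\le1/2$. Hence $\int_0^{u_1}\rho^{-2}du\le C/r_1$.

Set $Y(u)=\int_R^{\rho(u)}r^2\theta^2dr$. Note that $-H(u,R)\le C$ and $S(r-3m)=rA-Sm\ge r-3M(0)$. So (2.3) gives

$$Y'+(SW)(u,\rho)=-H(u,R)-\int_R^\rho S(r-3m)\theta^2dr\le C-Y/\rho .$$

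Since $(\rho^{-2})'=A\rho^{-3}\le\rho^{-3}$, it follows that

$$(Y\rho^{-2})'+SW\rho^{-2}\le C\rho^{-2}.$$

Integrating, with $Y(0)\le C$, proves (2.4).

Next integrate $2D\theta=G$ along the ray. We have $A_r\le2M(0)/r^2$ and $|f|\le C(1+W)$. Gronwall's inequality and (2.4) give $|\theta(u_1,r_1)|\le C/r_1$. Integration from $R$ then bounds $w$.

Suppose the derivative bounds hold below order $k$. Then (1.1) and (2.2) give $\partial_r^jA=O(r^{-1-j})$ for $1\le j\le k+1$. Differentiating (1.2) yields

$$2D\partial_r^k\theta=O(r^{-2})\,\partial_r^k\theta+O\big(r^{-2-k}(\log r)^{c_k}\big).\tag{2.5}$$

Integration along the ray completes the induction. ∎

## 3. An amplitude bound in flat space

Call a smooth solution of

$$w_{tt}-w_{rr}=f(w)/r^2\qquad\text{on }\mathbb R\times(0,\infty)$$

*tame* if $|\partial^\alpha w|\le C_\alpha r^{-|\alpha|}$ for all $\alpha$, including $\alpha=0$. Tameness is preserved by time translation, time reflection, scaling and $w\mapsto-w$.

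We use two facts about the unit sphere $S^2$ with normalized measure.

* Every positive solution of $-\Delta\phi+\phi=\phi^3$ equals $1$ [BV, Theorem 6.1].
* $\|\phi\|_4^2\le\|\nabla\phi\|_2^2+\|\phi\|_2^2$ [BV, Be].

**Proposition 4.** *Every tame solution satisfies $w^2\le2\log2<(6/5)^2$.*

*Proof.* **Step 1: uniqueness from a ray.** Put $u=t-r$ and $v=t+r$. Then $w_{uv}=f/(v-u)^2$, and $w_u\to0$ as $v\to\infty$. For $v>\max(u,0)$,

$$w(u,v)=w(0,v)-\int_0^u\!\!\int_v^\infty\frac{f(w)}{(v'-u')^2}\,dv'du' .$$

Suppose two tame solutions agree on $\{u=0,\ v>v_0\}$, where $v_0\ge0$. Fix $v>v_0$, and let $d(u)$ be the supremum over $v'\ge v$ of the modulus of their difference. For $u<v$,

$$d(u)\le C\Big|\int_0^u \frac{d(u')}{v-u'}du'\Big|,$$

so $d=0$. Thus the solutions agree on all of $\{v>v_0\}$.

**Step 2: if $w$ is constant on each of the rays $t=\pm r$, then $w\equiv0$ or $w\equiv\pm1$.** By Step 1 and its time reflection, $w$ equals all its rescalings. So $w=\phi(t/r)$, where $\phi$ is smooth and bounded on $\mathbb R$ and

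$$((1-x^2)\phi')'=\phi-\phi^3 .$$

Suppose $\phi(1)>1$. The identity $(x^2-1)\phi'=\int_1^x(\phi^3-\phi)$ shows that $\phi$ increases for $x>1$ and that $\phi'\ge c/(x+1)$. This contradicts boundedness. By symmetry, $|\phi(\pm1)|\le1$.

The function $J=\frac12(1-x^2)\phi'^2+W(\phi)$ satisfies $J'=x\phi'^2$, so $J\le1/4$ on $[-1,1]$. At a zero of $\phi$ in $(-1,1)$ we would have $\phi'=0$, and hence $\phi\equiv0$ on $[-1,1]$.

If there is no such zero, regard $x$ as the height function on $S^2$. By the strong maximum principle, one of $\pm\phi$ is a positive solution of $-\Delta\phi+\phi=\phi^3$, so it equals $1$. In both cases, Step 1 and its reflection show that $w$ is constant everywhere.

**Step 3: a monotone quantity.** We use a similarity-variable energy as in Antonini–Merle [AM], with $r$ playing the role of time. Write $w=\phi(s,x)$ with $s=\log r$ and $x=t/r$. Then

$$\phi_{ss}-((1-x^2)\phi_x)_x+\phi-\phi^3=\phi_s+2x\phi_{sx}.$$

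Let $\langle\cdot\rangle$ denote the average over $x\in[-1,1]$, and set

$$Q=\langle(1-x^2)\phi_x^2+\phi^2\rangle,\qquad E=\tfrac12\langle\phi_s^2\rangle+\tfrac12Q-\tfrac14\langle\phi^4\rangle .$$

The function $E$ is bounded, and

$$E'(s)=\tfrac12\big(\phi_s(s,1)^2+\phi_s(s,-1)^2\big).$$

As $\lambda\to0$ or $\infty$, the rescalings $w(\lambda t,\lambda r)$ have tame subsequential limits in $C^\infty_{\rm loc}$. Each limit has constant $E$, so it equals $0$ or $\pm1$ by Step 2. Hence $E(\pm\infty)\in\{0,1/4\}$.

We may assume $w$ is nonconstant. Then $E$ is nonconstant by Step 2, so $E(-\infty)=0$ and $E(\infty)=1/4$. The limits as $\lambda\to0$ therefore vanish, and $Q(-\infty)=0$.

We claim that $E(s)<1/4$ for every $s$. Otherwise $w$ is constant on $\{t=r\ge r_0\}$ for some $r_0$. That constant is $\pm1$, the value of the limit as $\lambda\to\infty$. By Step 1, $w$ is constant on $\{v>2r_0\}$. This region contains both rays from $(t,r)=(3r_0,0)$. Step 2, applied to a translate, makes $w$ constant, a contradiction.

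**Step 4: a potential well.** We argue as in Payne–Sattinger [PS]. The Sobolev inequality above gives $\frac12Q-\frac14Q^2\le E<\frac14$. Thus $Q$ never equals $1$, and so $Q<1$ for all $s$. Finally,

$$\phi(s,0)=\langle\phi\rangle-\langle\operatorname{sgn}(x)(1-|x|)\phi_x\rangle .$$

By Cauchy–Schwarz,

$$\phi(s,0)^2\le\Big(1+\int_0^1\frac{1-x}{1+x}dx\Big)Q\le2\log2 .$$

This bounds $w(0,r)$. Translating in $t$ finishes the proof. ∎

## 4. Late-time limits are static

Return to the future-complete solution and let $u_n\to\infty$. Proposition 3, (1.2), (2.1) and $\nu\in L^2$ give equicontinuity of the translates $w(u_n+u,r)$ and their $r$-derivatives. A subsequence therefore converges, with all $r$-derivatives, locally uniformly on $\mathbb R\times[R,\infty)$.

The same bounds control the tails of the integrals, and $\nu(u_n+\cdot)\to0$ in $L^2_{\rm loc}$. So the limit satisfies

$$\begin{gathered}
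S=\exp\Big(-\int_r^\infty\frac{2\theta^2}{s}ds\Big),\qquad rA=r-2M_\infty+\int_r^\infty(1-S+2SV)\,ds,\\
2w_u=A\theta-\int_r^\infty\frac{Sf}{s^2}ds .
\end{gathered}\tag{4.1}$$

The ingoing rays converge too. Hence the limit inherits Proposition 3, with the integral in (2.4) taken over $(-\infty,u_1]$. In the next two lemmas, $w$ denotes this limit.

**Lemma 5.** *For all $j,k\ge0$, $|\partial_u^j\partial_r^kw|\le C_{j,k}r^{-j-k}$.*

*Proof.* For $s\ge r$ we have $|w(u,s)|\le|w(u,r)|+C\log(s/r)$. So (4.1) gives $|Dw|\le C(1+|w|^3)/r$.

Suppose $|w(u_1,r_1)|=K\ge4$. Along the ingoing ray, for $u_1-cr_1/K^2\le u\le u_1$, we then have $K/2\le|w|\le2K$ and $r_1\le\rho\le2r_1$. Now (2.4) gives $c'K^2/r_1\le C/r_1$. Thus $w$ is bounded.

We can now repeat the induction (2.5) without logarithms. We integrate from $u=-\infty$, where $\rho\to\infty$ and $\partial_r^k\theta\to0$. This proves the case $j=0$.

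Suppose the bounds hold for $j\le j_0$ and all $k$. By (4.1), the same bounds hold for $S$ and $A$. The right side of the last equation in (4.1) then obeys them with an extra factor $r^{-1}$. This is the case $j_0+1$. ∎

**Lemma 6.** *For some $R_1\geq R$, the limit is independent of $u$ on $r\ge R_1$.*

*Proof.* First, $|w|\le6/5$ on $r\ge R_1$ if $R_1$ is large. Otherwise choose points $(u_j,r_j)$ with $r_j\to\infty$ and $|w|>6/5$. By Lemma 5, a subsequence of $w(u_j+r_ju,r_jr)$ converges in $C^\infty_{\rm loc}$, while the rescaled $S$ and $A$ tend to $1$. With $t=u+r$, the limit is a tame solution, contradicting Proposition 4.

Taking suprema over $\mathbb R\times[R_1,\infty)$, define

$$\alpha=\sup r^2|w_{uu}|,\qquad\beta=\sup r^3|\theta_{uu}|,\qquad\eta=\alpha+\beta\le C .$$

All constants below are independent of $R_1$.

If $|y|\le L$ on $\mathbb R$, Taylor expansion of the nonnegative functions $L\pm y$ gives Landau's inequality $y'^2\le2(L-|y|)\sup|y''|$. Therefore

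$$r^2w_u^2\le2\alpha\big(\tfrac65-|w|\big),\qquad r^4\theta_u^2\le C\beta .$$

Differentiating the first two formulas in (4.1), we obtain

$$|\partial_u^jS|+|\partial_u^jA|+r|\partial_u^jA_r|\le C\eta^{j/2}r^{-2-j}\qquad(j=1,2).\tag{4.2}$$

For $0\le y\le6/5$, maximizing two quadratics gives

$$|1-3y^2|+12y(\tfrac65-y)\le\max(4.456,\ 4.76)<5 .$$

Since $\partial_u^2f=(1-3w^2)w_{uu}-6ww_u^2$, it follows that

$$|(Sf)_{uu}|\le5\alpha r^{-2}+C\eta r^{-4}.\tag{4.3}$$

These bounds give $G_u=O(\eta^{1/2}r^{-3})$ and $G_{uu}=O(\alpha r^{-4}+\eta r^{-5})$. Differentiating $2D\theta=G$ once and twice in $u$ yields

$$A\theta_{ru}=2\theta_{uu}-A_u\theta_r-G_u=O(\eta^{1/2}r^{-3}),$$

$$2D\theta_{uu}=G_{uu}+2A_u\theta_{ru}+A_{uu}\theta_r=O(\alpha r^{-4}+\eta r^{-5}).$$

Similarly, (4.1)–(4.3) give

$$|2Dw_{uu}|=\Big|2A_u\theta_u+A_{uu}\theta-\int_r^\infty\frac{(Sf)_{uu}}{s^2}ds\Big|\le\tfrac53\alpha r^{-3}+C\eta r^{-5}.$$

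Along ingoing rays, $2D=-A\,d/dr$ and $A^{-1}\le1+C/R_1$. Both $w_{uu}$ and $\theta_{uu}$ vanish at infinity. Integrating from there gives

$$\beta\le C\alpha+C\eta/R_1,\qquad\alpha\le\tfrac56\alpha+C\eta/R_1 .$$

For large $R_1$ these force $\alpha=0$. So $w$ is affine in $u$. Being bounded, it is independent of $u$, and so are $S$ and $A$. ∎

Write $Z=(w,\theta,S,A)$ for the original solution. Let $Z_*$ be the static solution just obtained, continued inward to its maximal interval $(r_h,\infty)$. By (4.1), its mass is $M_\infty$.

**Lemma 7.** *We have $r_h\ge r_-$, and $Z(u_n+u,r)\to Z_*(r)$ locally uniformly on $\mathbb R\times(r_h,\infty)$. In particular, $Z_*$ is admissible.*

*Proof.* The equations $w_r=\theta$, (1.1) and (1.2) have the form

$$(\partial_r+c_i\partial_u)Z_i=F_i(r,Z),\qquad(c_i)=(0,-2/A,0,0),$$

where $F$ is smooth for $r,A>0$. Since $Z_*$ is static,

$$(\partial_r+c_i\partial_u)(Z_i-Z_{*i})=F_i(r,Z)-F_i(r,Z_*).$$

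Fix $r_0$ with $\max(r_h,r_-)<r_0<R_1$, and let $\gamma=\min_{[r_0,R_1]}A_*>0$. For $L>0$, consider the trapezoid

$$r_0\le r\le R_1,\qquad|u-u_n|\le L+4(r-r_0)/\gamma .$$

Let $d_n(r)$ be the maximum of $|Z-Z_*|$ on its slice at radius $r$.

As long as $d_n\le\gamma/2$ on $[r,R_1]$, we have $|c_i|\le4/\gamma$ there. So characteristics from that slice reach $R_1$ inside the trapezoid, and

$$d_n(r)\le Cd_n(R_1)+C\int_r^{R_1}d_n .$$

Since $d_n(R_1)\to0$, Gronwall's inequality and continuity give $d_n\to0$ uniformly.

Finally, (a) and $(rA)_r\le1$ imply $rA\le r-r_-$. If $r_h<r_-$, passing to the limit would give $A_*(r_-)=0$, which is impossible. ∎

## 5. Uniqueness of the limit

We use the following standard facts about static solutions [BFM, SWYM].

* Those regular at the centre have $w=\pm(1-br^2+\cdots)$, with $(w,m)$ analytic in $(r,b)$ near $r=0$. A soliton has $0\le b\le1$ (see [SWYM, Theorem 4.1]).
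* Those regular at a nondegenerate horizon have $(w,m)$ locally analytic in $(r,r_h,w_h)$, where $w_h=w(r_h)$.
* Those of mass $M$ with $(w,rw')\to(1,0)$ form a family $Z_a$, analytic in $(1/r,a)$, with $w=1-a/r+O(r^{-2})$.

For the last item, note that $(1/r,w,rw',m)$ solves an analytic autonomous system in $\log r$. The equilibria $(0,1,0,M)$ form a normally hyperbolic line, with normal eigenvalues $-1,-1,2$. The family $Z_a$ lies on, and parametrizes, the part $1/r>0$ of the stable manifold of one such equilibrium.

**Lemma 8.** *For fixed $M$, the set $\mathcal A=\{a:Z_a\text{ is admissible}\}$ is closed, lies in $[0,\infty)$, and contains no nontrivial interval.*

*Proof.* The condition that $N>1$ somewhere is open in $a$, so $\mathcal A$ is closed.

For an admissible solution, $Aw'$ vanishes at both ends of $(r_h,\infty)$. Testing $(Aw')'=-Sf/r^2$ against $(w-1)_+$ and $(-w-1)_+$ shows that $|w|\le1$. Hence $a\ge0$.

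By (2.3), $H'=\frac12S'r(r-3m)\le(\frac12Sr^2)'$. Also $H(r_h)\le0$. Since $H=\frac12Sr^2(Nw'^2-V)$, we get

$$Nw'^2\le1+V .\tag{5.1}$$

**Step 1: $r_h$ is continuous on $\mathcal A$, and $w_h$ is continuous where $r_h>0$.** At a point where $r_h=0$, this follows from continuous dependence for ODEs.

Suppose $r_h(a_*)>0$. Following [BFM], define $\tau$ and $\kappa$ by

$$\frac{dr}{d\tau}=r\sqrt N,\qquad\kappa=\frac{1+N+2Nw'^2-2V}{2\sqrt N}.$$

The static equations give $d\kappa/d\tau=1+2Nw'^2-\kappa^2$. At the horizon, $1-2V=rN'>0$, so $\kappa\to+\infty$ there.

Given a large $L$, choose $r_1>r_h(a_*)$ close to $r_h(a_*)$ with $\kappa(r_1)>L$. This inequality persists for nearby $a\in\mathcal A$. By (5.1), $Nw'^2$ is uniformly bounded while $r\ge r_h(a_*)/2$. Going inward, the Riccati equation therefore limits the remaining $\tau$-length to $2/L$. Both $dr/d\tau$ and $dw/d\tau$ are bounded there. So $(r_h(a),w_h(a))$ is within $C/L$ of $(r_1,w_a(r_1))$, which proves continuity.

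**Step 2: analytic continuation.** Fix $a_*\in\mathcal A$ and $r_1$ slightly larger than $r_h(a_*)$. Put $\Gamma(a)=(w_a,w_a',m_a)(r_1)$. This curve is analytic near $a_*$.

Evaluate the local family at the horizon or centre at $r_1$ in the same way. This gives an analytic map $\Phi$ of $(r_h,w_h)$ or of $b$. It is an immersion, because a nonzero parameter variation gives a nonzero solution of the linearized ODE. Indeed, $\partial_bw=\mp r^2+\cdots$ at the centre, while at a horizon

$$\delta m=(\tfrac12-V)\,\delta r_h,\qquad\delta w=\delta w_h-w'\delta r_h .\tag{5.2}$$

So $\Phi$ locally parametrizes an analytic submanifold $\Sigma$.

Suppose $\Gamma(a_k)\in\Sigma$ for a sequence $a_k\to a_*$ with $a_k\ne a_*$. By analyticity, $\Gamma(a)\in\Sigma$ for all $a$ near $a_*$. These solutions are admissible, since $m$ increases from $r_h/2\ge0$. Thus $a_*$ is an interior point of $\mathcal A$.

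By Step 1, this applies to every non-isolated $a_*\in\mathcal A$ with $r_h(a_*)>0$. Near such a point, with $\delta=\partial_a$, the static equations give the "first law"

$$(S\,\delta m-2Aw'\,\delta w)'=0 .$$

The expression in parentheses vanishes at infinity because $M$ is fixed. So $\delta m=0$ at the horizon, and (5.2) gives $\delta r_h=0$. Thus $r_h$ is locally constant on $\mathcal A$ wherever it is positive.

**Step 3.** Suppose $\mathcal A$ contains a maximal nontrivial interval, and let $a_*\in\mathcal A$ be its left endpoint. By Steps 1 and 2, $r_h$ is constant on this interval.

If $r_h>0$, then $a_*$ is interior by Step 2, a contradiction. If $r_h=0$, take $a_k\downarrow a_*$. After passing to a subsequence, the signs $w_{a_k}(0)$ agree and $b(a_k)\in[0,1]$ converges. By continuity of $\Phi$, its limit is $b(a_*)$. So $\Gamma(a_k)\in\Sigma$ for large $k$, and $a_*$ is again interior, a contradiction. ∎

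**Proof of Theorem 1.** Let $\Omega$ be the set of limit points of the bounded continuous curve $u\mapsto Z(u,R)$ as $u\to\infty$. It is nonempty, compact and connected. By §4, each of its points is the value at $R$ of an admissible solution of mass $M_\infty$.

Hence $\Omega$ is covered by at most one Reissner–Nordström point, the compact sets

$$\{Z_a(R):a\in\mathcal A\cap[0,j]\},\qquad j\in\mathbb N,$$

and their images under $w\mapsto-w$. The map $a\mapsto Z_a(R)$ is continuous and injective, so these sets are zero-dimensional by Lemma 8.

A countable union of closed zero-dimensional subsets of $\mathbb R^4$ is zero-dimensional [HW, Chapter II]. Therefore $\Omega$ is a single point. By ODE uniqueness, all subsequential limits $Z_*$ coincide. Lemma 7 now gives the theorem. ∎

## 6. Proof of Theorem 2

### Local theory

With $w=1+\int_{2\mu}^r\theta$ and (1.5), equation (1.2) is the transport equation $2\theta_u-A\theta_r=G$. Since $A(u,2\mu)=0$, no boundary condition is needed.

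On sets bounded in $\|\cdot\|_0$, formula (1.5) shows that $A$ and $A_r$ are bounded, and that

$$\sup|A-\tilde A|+\|G-\tilde G\|_0\le C\|\theta-\tilde\theta\|_0 .$$

For $k\ge1$ it gives $\|G\|_k\le C(1+\|\theta\|_k)$ and $|\partial_r^jA|\le Cr^{-1-j}$ for $1\le j\le k+1$. Here $C$ depends only on $k$, $\mu$ and $\|\theta\|_{k-1}$.

Integrating along characteristics, the iteration $2\theta^{n+1}_u-A^n\theta^{n+1}_r=G^n$ is bounded in $\|\cdot\|_1$ and contracts in $\|\cdot\|_0$ for a short time. The higher norms obey linear Gronwall inequalities. So there is a unique smooth solution, which continues as long as $\|\theta\|_0$ stays bounded. The difference estimate also gives continuous dependence in $\|\cdot\|_0$ on compact time intervals.

Take an ingoing ray starting close to, but outside, $r=2\mu$. To its left, $\sup|\theta|$ obeys a homogeneous Gronwall inequality with zero data. So $w=1$ and $m=\mu$ there. By (1.1) and (1.2),

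$$(Sm_u)_r=2A\theta\theta_u-2Sfw_u/r^2=-\partial_r\big[2w_u(w_u-A\theta)\big].$$

Integrating from $2\mu$ proves (1.3). In particular, $M$ is nonincreasing and (2.2) holds.

### Global existence

We choose $K=K(B)$ large, and then $\mu\ge K^2$ with $B/\mu\le\mu/8$. Suppose $|w|\le K$ on $[0,U]\times[2\mu,4\mu]$.

On this region $V\le1/8$, so $rA\ge\frac34\int_{2\mu}^rS$. For $r\ge3\mu$, (2.2) gives $A\ge1/4$. Thus $N>0$ for all $r>2\mu$, and

$$\mu\le m\le\mu+B/\mu .\tag{6.1}$$

By (1.4), $2|P|\le\frac{K^3}{4\mu^2}\int_{2\mu}^rS$ for $r\le4\mu$. Along ingoing rays in this region, we obtain the red-shift bound and mass formula

$$\zeta:=\frac{dw}{dr}=-\frac{2P}A,\qquad|\zeta|\le\frac{2K^3}{\mu},\qquad\frac{dm}{dr}=N\zeta^2+V .\tag{6.2}$$

On $[3\mu,4\mu]$, (6.1) gives $\operatorname{osc}w\le2\sqrt B$ and $\min(1-w^2)^2\le32B$. So $|w|\le C_B$ there. Take $K\ge2\max(B,C_B)$.

Suppose $|w|$ reaches $K$ at a point with $r<3\mu$. Follow the ingoing ray backward until $u=0$ or $r=3\mu$, where $|w|\le K/2$. By (6.2), the ray contains a segment of $r$-length at least $\mu/(4K^2)$ on which $|w|\ge K/2$. On that segment $V\ge K^4/(1152\mu^2)$, so $m$ changes by at least $K^2/(4608\mu)$. This contradicts (6.1) once $K^2>4608B$. The bound $|w|<K$ on $[2\mu,4\mu]$ therefore persists.

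For all $r$, (6.1) gives

$$|P|\le C\int_{2\mu}^\infty(1+W)s^{-2}ds\le C,$$

so $|w|\le B+Cu$. Also $D|r^2\theta|\le M(0)r^{-2}|r^2\theta|+\frac12|f|$. Hence $\|\theta\|_0$ is bounded on bounded time intervals, and the solution is future complete. Theorem 1 applies with $r_h\ge2\mu$, proving part 1.

### The two basins are open

**Lemma 9.** *There is $\varepsilon=\varepsilon(B,\mu)>0$ with the following property. Suppose that for some $u_0\ge0$ and $r_1\in(2\mu,3\mu)$,*

$$r_1N(u_0,r_1)<\varepsilon,\qquad M(u_0)-m(u_0,r_1)<\varepsilon .\tag{6.3}$$

*Then $w(u_0,3\mu)\ne0$, and the limit is Schwarzschild with $w_*\equiv\operatorname{sgn}w(u_0,3\mu)$.*

*Proof.* Follow the ingoing ray $\rho$ forward from $(u_0,r_1)$. If $\varepsilon$ is small, (6.2) gives

$$\frac{d(rN)}{dr}=1-2N\zeta^2-2V\ge\tfrac12$$

while $rN\le\varepsilon$. So $rN$ decreases along the ray. Since it stays positive, $\rho>r_1-2\varepsilon$ and $2m>r_1-3\varepsilon$ on the ray. Hence

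$$\int_{\rho(u)}^\infty(N\theta^2+V)\,dr<3\varepsilon\qquad(u\ge u_0).$$

For small $\varepsilon$, this forces $|1-w^2|<1/2$ on $[3\mu,4\mu]$. The sign of $w(u,3\mu)$ therefore never changes.

We have $\lim\rho\le r_h$, since otherwise $-\rho'=A/2$ would stay bounded below by a positive constant. Thus the static limit, which we now write as $w$, satisfies $\int_{r_h}^\infty V\le3\varepsilon$. The argument for (6.2), integrated from $r_h$, bounds $|w'|$ on $[r_h,4\mu]$. This interval has length at least $\mu$. Consequently

$$\delta_0:=\max_{[r_h,4\mu]}W<1/256$$

if $\varepsilon$ is small.

For $r\ge4\mu$, (2.3) gives $H'=S(r-3m)w'^2\ge rw'^2/32$. Moreover $H(4\mu)\ge-\delta_0$ and $H(\infty)\le0$. Hence

$$H\ge-\delta_0\ \text{ on }[4\mu,\infty),\qquad\int_{4\mu}^\infty rw'^2dr\le32\delta_0<\tfrac18 .$$

Wherever $|w|\le1/2$, we have $SW\ge9/256$, so the first inequality gives $r|w'|\ge1/4$. If $|w|$ fell from $1/2$ to $0$, the integral would be at least $1/8$. So $w$ has no zero.

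Since $|w|\le1$, the function $f(w)$ does not change sign. But

$$\int_{r_h}^\infty Sfr^{-2}dr=-\big[Aw'\big]_{r_h}^\infty=0 .$$

Therefore $w\equiv\pm1$. ∎

Suppose a solution converges to Schwarzschild. Then (6.3) holds for $r_1$ slightly above $2M_\infty$ and $u_0$ large. By continuous dependence, both (6.3) and the sign of $w(u_0,3\mu)$ persist for nearby data. Thus $\mathcal D_\pm$ are disjoint open sets. As in [DKSW, §7], they cannot cover a path joining them. This proves part 2.

### Shooting to a coloured black hole

A Reissner–Nordström limit with $r_h\ge2\mu>1$ has mass

$$\frac{r_h}2+\frac1{2r_h}\ge\mu+\frac1{4\mu}.$$

So an element of $\mathcal T$ with $M(0)<\mu+1/(4\mu)$ converges to a coloured black hole. It remains to construct a path below this mass.

The sharp Hardy constant is $1/4<1$. Hence the form $\int(\psi'^2-\psi^2/r^2)\,dr$ is negative on two disjointly supported functions in $C_c^\infty(4\mu,\infty)$. Choose a nonzero linear combination $\psi$ of them with $\int\psi r^{-2}dr=0$. Uniformly for $|c|\le1$,

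$$\begin{aligned}
\mathcal E(c,d)&:=\int_{2\mu}^\infty\Big(d^2\psi'^2+\frac{2W(c+d\psi)}{r^2}\Big)dr\\
&=\frac{(1-c^2)^2}{4\mu}+d^2\int\Big(\psi'^2-\frac{(1-3c^2)\psi^2}{r^2}\Big)dr+O(|d|^3).
\end{aligned}$$

Near $c=0$ the quadratic coefficient is negative. Away from $c=0$ the first term is uniformly below $1/(4\mu)$. So for small $\xi>0$,

$$\max_{|c|\le1}\mathcal E\big(c,\xi(1-c^2)\big)<\frac1{4\mu}.$$

Put $r_1=2\mu+\sigma$ with $\sigma>0$ small. Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=0$ near $2\mu$, and $\chi=1$ on $[r_1,\infty)$. Define

$$w_c=1+(c-1)\chi+\xi(1-c^2)\psi,\qquad-1\le c\le1 .$$

For small $\xi$ we have $|w_c|<2$. Then $V<1/2$, so (1.5) and (1.4) give $0<N\le1$ for $r>2\mu$. Hence $\mu\le m(r_1)<r_1/2$, and for small $\sigma$,

$$M(0)\le\mu+\frac\sigma2+\mathcal E\big(c,\xi(1-c^2)\big)<\mu+\frac1{4\mu}.$$

For $c=\pm1$, we have $w_c=\pm1$ on $[r_1,\infty)$. So $M(0)=m(r_1)$ and $r_1N(r_1)\le\sigma$. Taking $\sigma<\varepsilon$, Lemma 9 gives $w_{\pm1}\in\mathcal D_\pm$. This proves part 3. ∎
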